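\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathscr O}
\newcommand{\frm}{\mathfrak m}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sI}{\mathscr I}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sL}{\mathscr L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
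\title{Strongly $F$-regular fourfolds have rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a fourfold over a perfect field of characteristic $p>0$ that admits a log resolution. We prove that if $X$ is strongly $F$-regular, or more generally Cohen--Macaulay of klt type, then it has rational singularities and satisfies Grauert--Riemenschneider vanishing. We also prove that normal isolated $F$-pure fourfold singularities with a good resolution are Du~Bois. There is no restriction on $p$. Both results follow from two theorems that hold in arbitrary dimension: an injectivity theorem for Witt vector cohomology with supports, and a vanishing theorem in top degree.
\end{abstract}
\subjclass[2020]{14B05, 14F17, 13A35, 14G17}
\keywords{Rational singularities, Du Bois singularities, $F$-regularity, Witt vectors}
\maketitle

\section{Introduction}

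In characteristic zero, klt singularities are rational \cite{Elk81} and log canonical singularities are Du~Bois, or DB for short \cite{KK10}. Rational and DB singularities are in turn preserved by small deformations, by theorems of Elkik \cite{Elk78} and of Kov\'acs and Schwede \cite{KS}. For rational singularities the essential tool is Grauert--Riemenschneider vanishing. For DB singularities it is the injectivity theorem of \cite{KS}, which also gives a short proof that $X$ is DB once $\O_X\to\underline\Omega{}^0_X$ has a left inverse.

In characteristic $p$, the counterparts of klt and log canonical singularities are the strongly $F$-regular and the $F$-pure ones. It is natural to expect them to be rational and DB, respectively. However, Grauert--Riemenschneider vanishing fails in every positive characteristic \cite{HK15}, so the usual proofs do not apply. We confirm the expectation in dimension four, with the DB statement limited to isolated singularities.

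\begin{mainthm}[Theorems \ref{thm.rational} and \ref{thm.DB}]
Let $X$ be a normal variety over a perfect field of characteristic $p>0$, and let $\pi\colon Y\to X$ be a log resolution.
\begin{enumerate}
\item[(a)] Suppose that $X$ is strongly $F$-regular, or more generally Cohen--Macaulay of klt type. Then for $i>0$ the sheaves $R^i\pi_*\O_Y$ and $R^i\pi_*\omega_Y$ are supported in codimension at least five. In particular, if $\dim X=4$, then $X$ has rational singularities.
\item[(b)] Suppose that $\dim X=4$ and that $\pi$ is a good resolution of an isolated singularity. If $X$ is $F$-pure, or more generally $F$-injective of lc type, then $X$ has DB singularities.
\end{enumerate}
\end{mainthm}

For smooth $X$ the vanishing in (a) is a theorem of Chatzistamatiou and R\"ulling \cite{CR11}. Klt threefolds have rational singularities for $p>5$ by \cite{HW19,ABL22}. The Cohen--Macaulay hypothesis cannot be omitted in general \cite{Tot19}. The closest earlier work is that of Baudin, Kawakami and R\"osler \cite{BKR}. They obtain $R^1\pi_*\omega_Y=0$ for Cohen--Macaulay schemes of klt type, and deduce (a) for threefolds. Beyond dimension three there are statements modulo $p$-torsion. See \cite{HW23} for Witt rationality of fourfolds with $p>5$, and \cite{Bau,BKR} for $\bQ_p$-rationality.

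The new difficulty in dimension four is the middle direct image. We control it by Theorem \ref{thm.injectivity}, which says that a Bockstein map on cohomology with supports is injective. As a consequence, for any projective resolution of any fourfold, Grauert--Riemenschneider vanishing holds as soon as $R^1\pi_*\omega_Y=0$ (Corollary \ref{cor.GR}).

The other ingredient is the vanishing of the top direct images of $\O_Y$ and of $\O_Y(-E)$, Theorem \ref{thm.top}. For Cohen--Macaulay singularities of klt type this is essentially the dual form of the theorem of \cite{BKR}. Since we need the log canonical case as well, we give an independent proof of both cases, using Wronskians and valuations.

We do not use the minimal model program. We do assume that a resolution is given, since its existence is not known in dimension four. Our method does not settle either statement in dimension five or more; see Remark \ref{rem.five}.

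\section{Preliminaries on resolutions and Witt vectors}

Throughout, $k$ is a perfect field of characteristic $p>0$. All schemes are separated and essentially of finite type over $k$, and differentials are taken over $k$. Thus a regular scheme $Y$ is locally a localization of a smooth one, and we take $\omega_Y=\det\Omega^1_Y$.

A \emph{resolution} of an integral scheme $X$ is a projective birational morphism $\pi\colon Y\to X$ with $Y$ regular. It is a \emph{log resolution} if its exceptional prime divisors form a simple normal crossing (snc) divisor. It is a \emph{good resolution} of an isolated singularity $x\in X$ if it is an isomorphism over $X\setminus\{x\}$ and $E=\pi^{-1}(x)_{\rm red}$ is an snc divisor.

A normal $X$ with a resolution $\pi$ has \emph{rational singularities} if it is Cohen--Macaulay and $R^i\pi_*\O_Y=0$ for $i>0$. This does not depend on $\pi$ by \cite{CR11}. By Grothendieck duality it implies $\mathbf R\pi_*\omega_Y\simeq\omega_X$. For a good resolution of a normal isolated singularity, the Du~Bois complex sits in an exact triangle
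\[
\mathbf R\pi_*\O_Y(-E)\longrightarrow\underline\Omega{}^0_X\longrightarrow k(x)\xrightarrow{+1}.
\]
So, as in characteristic zero, $X$ has \emph{DB singularities} if $R^i\pi_*\O_Y(-E)=0$ for $i>0$.

A normal scheme is of \emph{klt type} (resp.\ \emph{lc type}) if locally there is a $\bQ$-divisor $\Delta\ge0$ such that $(X,\Delta)$ is klt (resp.\ log canonical). Strongly $F$-regular schemes are Cohen--Macaulay and of klt type. Normal $F$-pure schemes are $F$-injective and of lc type. For the existence of the boundaries see \cite[Section 4]{SS10} and \cite[Theorem 3.3]{HW02}.

We will repeatedly work in the following \emph{local setting}: $(R,\frm)$ is a local domain of dimension $d$, the map $\pi\colon Y\to X=\Spec R$ is a resolution, and $Z=\pi^{-1}(\frm)$. By Grothendieck duality and local duality, for every locally free sheaf $\sE$ on $Y$,
\begin{equation}\label{eq.duality}
H^i_Z(Y,\sE)\ \text{ is the Matlis dual of }\ H^{d-i}(Y,\omega_Y\otimes\sE^\vee).
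\end{equation}
Serre vanishing then shows that, for every ample line bundle $\sL$,
\begin{equation}\label{eq.serre}
H^i_Z(Y,\sE\otimes\sL^{-m})=0\qquad\text{for } i<d\text{ and } m\gg0.
\end{equation}

Next let $Y$ be any regular integral scheme, with function field $K$, and let $D$ be a $\bQ$-divisor on $Y$. Following Tanaka \cite{Tan22}, let $W_n\O_Y(D)\subseteq W_n(K)$ be the sheaf of Witt vectors $(f_0,\dots,f_{n-1})$ with $f_i\in\O_Y(\lfloor p^iD\rfloor)$. There are exact sequences of sheaves of abelian groups
\begin{equation}\label{eq.V}
0\to W_{n-1}\O_Y(pD)\xrightarrow{V}W_n\O_Y(D)\to\O_Y(\lfloor D\rfloor)\to0.
\end{equation}
Frobenius maps $W_n\O_Y(D)$ to $W_n\O_Y(pD)$. We also use Serre's additive map \cite{Ser58}
\[
\sigma_n\colon W_n(K)\to\Omega^1_K,\qquad \sigma_n(f_0,\dots,f_{n-1})=\sum_if_i^{\,p^{n-1-i}-1}df_i.
\]
The next lemma is familiar from the theory of quasi-$F$-splittings \cite{KTTWYY}. We include a proof.

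\begin{lemma}\label{lem.serremap}
Suppose that $D$ is supported on a reduced snc divisor $\Sigma$, and put $\sG=\Omega^1_Y(\log\Sigma)(\lfloor p^nD\rfloor)$ and $\sB=\sG\cap\sigma_n(W_n(K))$. Then
\[
0\to W_n\O_Y(D)\xrightarrow{F}W_n\O_Y(pD)\xrightarrow{\sigma_n}\sB\to0
\]
is exact. Moreover, $H^1_Z(Y,\sB)\to H^1_Z(Y,\sG)$ is injective for every closed subset $Z\subsetneq Y$.
\end{lemma}

\begin{proof}
Writing the terms of $\sigma_n$ as $f_i^{p^{n-1-i}}\dlog f_i$, we see in codimension one that $\sigma_n$ maps $W_n\O_Y(pD)$ into $\sG$.

Work at a point, with \'etale coordinates $x_1,\dots,x_\nu$ that include equations of the components of $\Sigma$. Each $f\in K$ is uniquely a sum $\sum_\alpha f_\alpha^px^\alpha$ with $0\le\alpha_j<p$. It lies in a monomial fractional ideal if and only if every term does. The Cartier operator $C$ sends a closed form $\sum g_j\dlog x_j$ to $\sum(g_j)_0\dlog x_j$. Hence it sends closed forms in $\sG$ to $\Omega^1_Y(\log\Sigma)(\lfloor p^{n-1}D\rfloor)$.

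We claim that $\sigma_n(f)\in\sG$ implies $f\in W_n\O_Y(pD)+FW_n(K)$. We have $C\sigma_n(f)=\sigma_{n-1}(f_0,\dots,f_{n-2})$. So by induction on $n$ we may assume that $f=V^{n-1}(g)$, and then $dg\in\sG$. This says that $\sum_\alpha\alpha_jg_\alpha^px^\alpha\in\O_Y(\lfloor p^nD\rfloor)$ for all $j$. Therefore $g-g_0^p\in\O_Y(\lfloor p^nD\rfloor)$, which proves the claim.

The same induction shows that $\ker\sigma_n=FW_n(K)$, and exactness follows. Finally, $\sG/\sB$ is a subsheaf of a constant sheaf, so $H^0_Z(Y,\sG/\sB)=0$.
\end{proof}

\section{The key injectivity}

In characteristic zero, Grauert--Riemenschneider vanishing says that $H^i_Z(Y,\O_Y)=0$ for $i<d$. In characteristic $p$ we show that no nonzero class of degree two lifts to Witt vectors of every length. We begin by cutting down to a surface.

\begin{lemma}\label{lem.surface}
In the local setting, assume $d\ge2$. Let $G\ge0$ be a divisor on $Y$ with $-G$ ample. Then either $H^i_Z(Y,\O_Y)=0$ for all $i\le2$, or there are a two-dimensional local setting $(T,Z_T)$, a dominant morphism $g\colon T\to Y$ with $Z_T=g^{-1}(Z)$, and a divisor $G_T\ge g^*G$ such that:
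\begin{enumerate}
\item[(i)] $H^i_Z(Y,\O_Y)\to H^i_{Z_T}(T,\O_T)$ is injective for $i\le2$;
\item[(ii)] $G_T$ has snc support and $-G_T$ is ample.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $d\ge3$. By \eqref{eq.serre} there is a line bundle $\sL$, generated by sections $s_0,\dots,s_r$, with $H^i_Z(Y,\sL^{-1})=0$ for $i\le 2$. Make the faithfully flat base change to $R'=R[t_0,\dots,t_r]_{\frm R[t]}$, and let $S\subseteq Y_{R'}$ be the zero scheme of $\sum t_js_j$. For $i\le2$, the group $H^i_Z(Y,\O_Y)$ injects into the corresponding group on $S$. If $S$ is empty, we are in the first case.

Otherwise $S$ is a localization of the total space of a vector bundle on $Y$. So it is regular and integral, and it dominates $Y$. In particular it is birational onto its image in $\Spec R'$, which is the spectrum of a local domain of dimension $d-1$. Repeating this step, we reach a surface.

Now blow up closed points until the total transform of $G$ has snc support. This gives $T$. Let $G'\ge0$ be an exceptional divisor for these blow-ups with $-G'$ relatively ample. Then $G_T=m\,g^*G+G'$ works for $m\gg0$.
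\end{proof}

The following consequence is known; compare \cite{IY}.

\begin{corollary}\label{cor.H1}
In the local setting, $H^1_Z(Y,\O_Y)=0$ if $d\ge2$.
\end{corollary}

\begin{proof}
A divisor $G$ as in Lemma \ref{lem.surface} exists because $\pi$ is the blow-up of an ideal. So we may assume $d=2$. A nonzero class is a section of $\O_Y(D)/\O_Y$ for some divisor $D>0$ supported in $Z$. If $D$ is minimal, then $D\cdot C\ge0$ for every component $C$ of $D$. This contradicts the negative definiteness of the curves in $Z$.
\end{proof}

We can now prove the main result of this section. The use of Lemma \ref{lem.serremap} in the proof is modeled on the argument in \cite{KTTWYY} that log Fano curves are quasi-$F$-split.

\begin{theorem}\label{thm.injectivity}
In the local setting, assume $d\ge3$. Then for $n\gg0$ the map $H^2_Z(Y,W_n\O_Y)\to H^2_Z(Y,\O_Y)$ is zero. Equivalently, the connecting map
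\[
H^2_Z(Y,\O_Y)\longrightarrow H^3_Z(Y,W_{n-1}\O_Y)
\]
is injective.
\end{theorem}

\begin{proof}
Choose $G\ge0$ with $-G$ ample. By \eqref{eq.serre}, after passing to a multiple we have $H^2_Z(Y,\O_Y(mG))=0$ for all $m\ge1$. By \eqref{eq.V},
\begin{equation}\label{eq.wittvan}
H^2_Z(Y,W_n\O_Y(G))=0\qquad\text{for all }n.
\end{equation}
We may assume that we are in the second case of Lemma \ref{lem.surface}. Let $\Sigma$ be the support of $G_T$. For rational $u>0$, the divisor $\lfloor uG_T\rfloor-\lfloor u\rfloor G_T$ takes only finitely many values. So \eqref{eq.serre}, applied on $T$, gives a constant $c$ with
\[
H^1_{Z_T}\bigl(T,\Omega^1_T(\log\Sigma)(\lfloor uG_T\rfloor)\bigr)=0\qquad\text{for all }u\ge c.
\]

Choose a rational $t>0$ with $\lfloor tG_T\rfloor=0$, and let $n$ satisfy $p^nt\ge c$. By Lemma \ref{lem.serremap}, the map
\[
F\colon H^2_{Z_T}\bigl(T,W_n\O_T(p^etG_T)\bigr)\longrightarrow H^2_{Z_T}\bigl(T,W_n\O_T(p^{e+1}tG_T)\bigr)
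\]
is injective for every $e\ge0$.

Let $\xi\in H^2_Z(Y,W_n\O_Y)$, and let $\xi_T$ be its image in $H^2_{Z_T}(T,W_n\O_T(tG_T))$. Choose $e$ with $p^et\ge1$. Then $F^e\xi_T$ is the image of $F^e\xi$ under
\[
H^2_Z(Y,W_n\O_Y)\to H^2_Z(Y,W_n\O_Y(G))\to H^2_{Z_T}\bigl(T,W_n\O_T(p^etG_T)\bigr).
\]
It vanishes by \eqref{eq.wittvan}, and hence $\xi_T=0$. Since $\lfloor tG_T\rfloor=0$, it follows that $\xi$ maps to zero in $H^2_{Z_T}(T,\O_T)$. By Lemma \ref{lem.surface}(i), it maps to zero in $H^2_Z(Y,\O_Y)$.
\end{proof}

\begin{corollary}\label{cor.GR}
In the local setting with $d\ge4$, if $H^3_Z(Y,\O_Y)=0$, then $H^2_Z(Y,\O_Y)=0$. In particular, if $\pi\colon Y\to X$ is a resolution of a fourfold and $R^1\pi_*\omega_Y=0$, then $R^i\pi_*\omega_Y=0$ for all $i>0$.
\end{corollary}

\begin{proof}
The hypothesis and \eqref{eq.V} give $H^3_Z(Y,W_n\O_Y)=0$ for all $n$, so Theorem \ref{thm.injectivity} applies. For the second assertion, localize at a closed point and use \eqref{eq.duality} and Corollary \ref{cor.H1}.
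\end{proof}

\section{Vanishing in top degree}

The goal of this section is the following theorem, in which $X$ need not be Cohen--Macaulay.

\begin{theorem}\label{thm.top}
In the local setting, assume that $R$ is normal, that $d\ge2$, and that $\pi$ is a log resolution. Let $E$ be the sum of the prime divisors contained in $Z$.
\begin{enumerate}
\item[(a)] If $X$ is of klt type, then $H^{d-1}(Y,\O_Y)=0$.
\item[(b)] If $X$ is of lc type, then $H^{d-1}(Y,\O_Y(-E))=0$.
\end{enumerate}
\end{theorem}

By duality we must show that no canonical form has a globally defined nonzero polar part along $Z$. The negativity lemma would do this if we could first contract the divisors on which the form has no pole. We work instead with a graded ring of initial forms, which need not be Noetherian. The next lemma supplies a substitute for its height one primes. Its proof adapts the construction of peak points of uniform algebras \cite{Bis59}.

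A \emph{semivaluation} on a ring $A$ is a map $w\colon A\to\bR\cup\{\infty\}$ with $w(0)=\infty$, $w(1)=0$, $w(fg)=w(f)+w(g)$ and $w(f+g)\ge\min\{w(f),w(g)\}$. It extends to fractions whose denominator has finite value.

\begin{lemma}\label{lem.peak}
Let $V=\bigoplus_{m\ge0}V_m$ be a graded domain. Let $u_0\ne0$ be homogeneous of positive degree, and let $h\in A=V[u_0^{-1}]$ be nonzero and homogeneous of negative degree. Then there is a semivaluation $w$ on $A$, with $w\ge0$ on $V$ and $w(h)<0$, that has the following property.
\begin{enumerate}
\item[(P)] Let $y_i=z_i/z_0$ for $1\le i\le r$, where $z_0,\dots,z_r\in A$ are homogeneous, $w(z_0)<\infty$ and $w(y_i)\ge0$. For every $\varepsilon>0$ there are an integer $s\ge1$ and a nonzero homogeneous $u\in V$ such that $w(u)\le\varepsilon s$ and $uy^\alpha\in V$ whenever $|\alpha|\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cM$ be the set of semivaluations on $A$ with $w\ge0$ on $V$ and $w(u_0)=1$, with the topology of pointwise convergence. This is the Berkovich spectrum of the completion of $A$ for the norm $\|f\|=\inf\{e^{-m}:f\in u_0^mV,\ m\in\bZ\}$. So $\cM$ is compact, and the spectral radius of $f$ is $\max_{\cM}e^{-w(f)}$ \cite[Theorems 1.2.1 and 1.3.1]{Ber90}. In particular, if $w(f)>0$ for all $w\in\cM$, then some power of $f$ lies in $u_0V$. Given finitely many such elements, all their monomials of sufficiently large degree therefore lie in $V$.

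Let $\mathcal C$ be the set of functions $w\mapsto w(g)/s$ on $\cM$, where $g\in A$ is nonzero and homogeneous and $s\ge1$ is an integer. These functions are continuous with values in $(-\infty,\infty]$. The set $\mathcal C$ contains the rational constants and is closed under sums and positive rational multiples.

Call a nonempty closed subset $P\subseteq\cM$ a \emph{peak set} if, for every open $U\supseteq P$ and every $\varepsilon>0$, there is $\varphi\in\mathcal C$ with
\[
\varphi\ge0\ \text{ on }\cM,\qquad\varphi\le\varepsilon\ \text{ on }P,\qquad\varphi\ge1\ \text{ off }U.
\]
By rescaling, the bound $1$ may be replaced by any positive constant. The space $\cM$ is a peak set. By compactness, so is the intersection of a chain of peak sets.

Suppose that $P$ is a peak set and that $\psi\in\mathcal C$ has a finite minimum $m$ on $P$. We claim that $P'=P\cap\{\psi=m\}$ is a peak set. Given an open $U\supseteq P'$, choose $\delta>0$ with $\psi>m+\delta$ on $P\setminus U$. Given $\varepsilon>0$, choose a rational $m'\in(m-\varepsilon,m)$. Then
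\[
U_1=\{\psi>m'\}\cap\bigl(U\cup\{\psi>m+\delta\}\bigr)
\]
is a neighborhood of $P$. Take $\varphi_1\in\mathcal C$ that is nonnegative, at most $\varepsilon$ on $P$, and so large off $U_1$ that $\psi-m'+\varphi_1\ge\delta$ there. Then $\psi-m'+\varphi_1$ is nonnegative, at most $2\varepsilon$ on $P'$, and at least $\delta$ off $U$. Since $\delta$ does not depend on $\varepsilon$, the claim follows.

The grading, suitably scaled, defines a point of $\cM$ at which $h$ has negative value. So the locus where $w(h)$ is minimal is a peak set on which $w(h)<0$. By Zorn's lemma it contains a minimal peak set $P$. By the claim, every function in $\mathcal C$ is constant on $P$. We show that any $w_0\in P$ satisfies (P).

Put $\mu(w)=\min_{0\le i\le r}w(z_i)$. This function equals $m=w_0(z_0)$ on $P$. Using the neighborhood $\{\mu>m-\varepsilon\}$, we find $\varphi\in\mathcal C$ with $\varphi(w_0)\le\varepsilon$ and $\varphi+\mu>m-\varepsilon$ on $\cM$. Choose a rational $m'\in(m-2\varepsilon,m-\varepsilon)$ and write $\varphi(w)-m'=w(g)/s_0$.

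Every $w\in\cM$ is positive on the elements $gz^\beta$ with $|\beta|=s_0$. Hence, for $l\gg0$ and $s=ls_0$, all the elements $g^lz^\beta$ with $|\beta|=s$ lie in $V$. Put $u=g^lz_0^s$. Then $uy^\alpha\in V$ for $|\alpha|\le s$, and $w_0(u)\le3\varepsilon s$.
\end{proof}

We also need Wronskians. Let $K$ be the function field of $Y$ and $\nu$ its transcendence degree over $k$. For $s\ge1$ put
\[
N=\binom{\nu+s}{\nu},\qquad M=\frac{Ns}{\nu+1}.
\]
There are $N$ multi-indices $\alpha\in\mathbb N^\nu$ with $|\alpha|\le s$, and their sum is $(M,\dots,M)$. The bundle of principal parts of order $s$ has rank $N$ and determinant $\omega_Y^{\otimes M}$. So elements $(f_\alpha)_{|\alpha|\le s}$ of $K$ have a Wronskian $\Wr(f_\alpha)\in(\Omega^\nu_K)^{\otimes M}$, which is additive in each entry. In \'etale coordinates $x$, with Hasse derivatives $\partial^{[\beta]}$,
\[
\Wr(f_\alpha)=\det\bigl(\partial^{[\beta]}f_\alpha\bigr)_{\alpha,\beta}\,(dx_1\wedge\dots\wedge dx_\nu)^{\otimes M}.
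\]
The \emph{log order} of an element of $(\Omega^\nu_K)^{\otimes M}$ along a prime divisor $\Gamma\subseteq Y$ is its order as a rational section of $\omega_Y(\Gamma)^{\otimes M}$. We use three properties.

\begin{enumerate}
\item[(W1)] If all $f_\alpha$ lie in $R$, then $\Wr(f_\alpha)$ is regular on the regular locus of $X$.
\item[(W2)] The log order of $\Wr(f_\alpha)$ along $\Gamma$ is at least $\sum_\alpha\operatorname{ord}_\Gamma f_\alpha$.
\item[(W3)] If $dy=dy_1\wedge\dots\wedge dy_\nu\neq0$, then $\Wr(fy^\alpha)=\pm f^N(dy)^{\otimes M}$.
\end{enumerate}
Property (W1) is clear. For (W2), take $x_1$ to be an equation of $\Gamma$; the operators $x_1^{\beta_1}\partial^{[\beta]}$ do not decrease $\operatorname{ord}_\Gamma$. For (W3), the matrix is triangular in the coordinates $y$.

\begin{proof}[Proof of Theorem \ref{thm.top}]
Put $\Theta=0$ in case (a) and $\Theta=E$ in case (b). By \eqref{eq.duality} we must show that $H^1_Z(Y,\omega_Y(\Theta))=0$. A nonzero class is a global section of $\omega_Y(\Theta+D)/\omega_Y(\Theta)$ for some divisor $D>0$ supported in $Z$. Taking $D$ minimal, we get
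\begin{equation}\label{eq.polar}
H^0\bigl(S,\omega_Y(\Theta+D)|_S\bigr)\neq0\quad\text{for every component $S$ of $D$}.
\end{equation}
We derive a contradiction from \eqref{eq.polar}.

\smallskip\noindent\emph{Step 1: choice of a component.}
Choose $\Delta\ge0$ such that $(X,\Delta)$ is klt, respectively log canonical. Choose $r\ge1$ with $r(K_X+\Delta)$ Cartier, and a generator $\theta\in(\Omega^\nu_K)^{\otimes r}$ of $\O_X(r(K_X+\Delta))$. Let $\Sigma=\sum E_i$ be the sum of the exceptional prime divisors. Let $v_i=\operatorname{ord}_{E_i}$, and let $a_i$ be the log discrepancy of $E_i$. Thus $\theta$ has log order $ra_i$ along $E_i$. Define integers $c_i$ by
\[
\Theta+D=\Sigma-\sum c_iE_i,
\]
and put $b_i=a_i-Cc_i$ for a large integer $C>1$.

If $E_i\subseteq D$, then $a_i>0\ge c_i$ in case (a), and $a_i\ge0>c_i$ in case (b). In both cases $b_i>0$ and $c_i<a_i$. For nonzero $f\in R$ put
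\[
\lambda(f)=\min\{v_i(f)/b_i: E_i\subseteq D\}.
\]
We claim that, for $C\gg0$,
\begin{equation}\label{eq.all}
v_i(f)\ge\lambda(f)\,b_i\qquad\text{for all $i$ and all nonzero $f\in R$}.
\end{equation}
If $E_i\not\subseteq\Theta+D$, then $c_i=1$, so $b_i<0$ and there is nothing to prove. The remaining case is (b) with $E_i\subseteq E$ and $E_i\not\subseteq D$. Then $b_i=a_i$ does not depend on $C$, while $b_l\ge C$ for $E_l\subseteq D$. So \eqref{eq.all} follows from Izumi's theorem: any two divisorial valuations centered at $\frm$ are bounded on $R$ by constant multiples of each other \cite{Ree89}.

Let $J$ be a minimal set of components of $D$ such that $\lambda=\min_{i\in J}v_i/b_i$. Choose $j\in J$ with
\begin{equation}\label{eq.max}
a_j/b_j\ge a_i/b_i\qquad\text{for all }i\in J,
\end{equation}
and write $S=E_j$ and $v=v_j$. Then $S$ is a regular projective variety of dimension $d-1\geq 1$ over $R/\frm$.

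\smallskip\noindent\emph{Step 2: choice of a valuation.}
Write $\ini(f)$ for the initial form of $f\in K^\times$ in the graded ring $\operatorname{gr}_vK\simeq k(S)[t^{\pm1}]$. Call $f\in R\setminus\{0\}$ \emph{admissible} if $\lambda(f)=v(f)/b_j$. The initial forms of admissible elements are exactly the nonzero homogeneous elements of a graded subring $V=\bigoplus_{m\ge0}V_m$. Indeed, $V_m$ is the image of the ideal $\{\lambda\ge m/b_j\}$.

By minimality of $J$, there is $f_0\in R$ with $v(f_0)/b_j<v_i(f_0)/b_i$ for all $i\in J\setminus\{j\}$. For any nonzero $f\in R$, the element $f_0^lf$ is admissible when $l\gg0$. Hence every homogeneous element of $\operatorname{gr}_vK$ is a quotient of homogeneous elements of $V$.

Choose a nonzero section in \eqref{eq.polar}, and lift it at the generic point of $S$ to a form $\eta\in\Omega^\nu_K$. Then
\[
h=\ini\bigl(\eta^{\otimes r}/\theta\bigr)
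\]
has degree $r(c_j-a_j)<0$. Let $S^\circ\subseteq S$ be a nonempty affine open set that misses the other components of $\Sigma$ and on which $t$ generates the conormal bundle. Choose a homogeneous $u_0\in V$ of positive degree such that $V[u_0^{-1}]$ contains $h$ and $\O(S^\circ)[t^{\pm1}]$. Let $w$ be given by Lemma \ref{lem.peak}, so that $w(h)<0$.

On $\O(S^\circ)$, the semivaluation $w$ comes from a valuation of the residue field of a point of $S^\circ$, trivial on $R/\frm$. Since $S$ is proper, this valuation has a center $\xi\in S$. Thus $w$ is defined and nonnegative on $\O_{S,\xi}$.

Choose \'etale coordinates $x_1,\dots,x_\nu$ on $Y$ at $\xi$, consisting of equations of the components of $\Sigma$ through $\xi$ together with units. The numbers $a_i,b_i,c_i$ of these components give vectors $a,b,c\in\bQ^\nu$, with entries zero at the unit coordinates. The values $w(\ini x_i)$ are finite. So there is a $\bQ$-linear map $\ell\colon\bQ^\nu\to\bR$ with $\ell(m)=w(\ini x^m)$ for $m\in\bZ^\nu$.

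Put $\dlog x=\bigwedge_i\dlog x_i$. At $\xi$, the sheaf $\omega_Y(\Theta+D)$ is generated by $x^c\dlog x$. Also $\theta=\delta^{-1}x^{ra}(\dlog x)^{\otimes r}$, where $\delta\in\O_{Y,\xi}$ is an equation of the strict transform of $r\Delta$. Therefore
\begin{equation}\label{eq.h}
h=g^r\cdot\delta|_S\cdot\ini\bigl(x^{r(c-a)}\bigr)\qquad\text{for some }g\in\O_{S,\xi}.
\end{equation}

\smallskip\noindent\emph{Step 3: $\ell(c)>0$.}
We first show that $\ell(b)\le0$. Put $B=\sum b_iE_i$. If $f$ is admissible, then by \eqref{eq.all} the $\bQ$-divisor $\Div(f)-\lambda(f)B$ is effective and does not contain $S$. Its restriction $\Gamma_f$ to $S$ depends only on $\ini f$, and it is numerically equivalent to $-\lambda(f)B|_S$. Effectivity at $\xi$ gives
\[
w(\ini f)\ge\lambda(f)\,\ell(b).
\]

Choose $y\in\O_{S,\xi}$ transcendental over $R/\frm$. It has a pole along some prime divisor $Q\subseteq S$. By (P), for every $\varepsilon>0$ there are $s\ge1$ and an admissible $f$ with $w(\ini f)\le\varepsilon s$ and $y^s\ini f\in V$. The last condition forces $\Gamma_f\ge sQ$. Taking degrees with respect to a polarization of $S$, we get $\lambda(f)\ge\kappa s$ for a constant $\kappa>0$ independent of $\varepsilon$. Letting $\varepsilon\to0$ shows that $\ell(b)\le0$.

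Thus $\ell(a)\le C\ell(c)$. By \eqref{eq.h},
\[
0>w(h)\ge r\,\ell(c-a)\ge r(1-C)\,\ell(c),
\]
and so $\ell(c)>0$.

\smallskip\noindent\emph{Step 4: the Wronskian.}
There is a basis $m_1,\dots,m_\nu$ of $\bZ^\nu$ with
\begin{equation}\label{eq.basis}
\ell(m_i)\ge0\ \text{ for all }i,\qquad\sum_i\ell(m_i)\le\ell(c).
\end{equation}
To see this, note that $\ell(c)$ is a positive element of $\ell(\bZ^\nu)$. If this group is cyclic with generator $\gamma>0$, take a basis with values $\gamma,0,\dots,0$. Otherwise, the Euclidean algorithm gives bases with arbitrarily small nonnegative values.

Put $y_i=x^{m_i}$. Then $dy=\pm x^{\sum m_i}\dlog x$, and
\[
h':=\ini\bigl((dy)^{\otimes r}/\theta\bigr)=\pm\,\delta|_S\cdot\ini\bigl(x^{r(\sum m_i-a)}\bigr).
\]
By \eqref{eq.h} and \eqref{eq.basis}, $w(h')\le w(h)<0$.

Apply (P) to the elements $\ini y_i$. For any $\varepsilon>0$ we obtain $s$ and $u$ with $w(u)\le\varepsilon s$, and admissible elements $f_\alpha$ with $\ini f_\alpha=u\cdot\ini y^\alpha$ for $|\alpha|\le s$. By (W1), the normality of $R$ and the effectivity of $\Delta$,
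\[
\Phi:=\Wr(f_\alpha)^{\otimes r}/\theta^{\otimes M}\in R.
\]
Put $\Lambda=\sum_\alpha\lambda(f_\alpha)$. Then (W2) gives
\begin{equation}\label{eq.Phi}
v_i(\Phi)\ge r(\Lambda b_i-Ma_i)\qquad\text{for all }i\in J.
\end{equation}

Choose $\tilde u\in K$ with $\ini\tilde u=u$. By additivity and (W2), replacing each $f_\alpha$ by $\tilde uy^\alpha$ changes the Wronskian only by terms of log order greater than $\Lambda b_j$ along $S$. By (W3), the new Wronskian is $\pm\tilde u^N(dy)^{\otimes M}$, which has log order exactly $\Lambda b_j$. So \eqref{eq.Phi} is an equality for $i=j$, and
\[
\ini\Phi=\pm\,u^{rN}(h')^M.
\]
By \eqref{eq.max} and \eqref{eq.Phi}, $\Phi$ is admissible, so $w(\ini\Phi)\ge0$. Consequently
\[
w(h')\ge-\frac{rN}{M}\,\varepsilon s=-r(\nu+1)\varepsilon.
\]
Since $\varepsilon$ is arbitrary, this contradicts $w(h')<0$.
\end{proof}

\section{Rational and DB fourfolds}

We are now ready to prove the two parts of the Main Theorem.

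\begin{theorem}\label{thm.rational}
Let $X$ be a Cohen--Macaulay variety of klt type, and let $\pi\colon Y\to X$ be a log resolution. Then for $i>0$ the sheaves $R^i\pi_*\O_Y$ and $R^i\pi_*\omega_Y$ vanish at every point of codimension at most four.
\end{theorem}

\begin{proof}
By Grothendieck duality it is enough to treat $R^i\pi_*\O_Y$. Localize at a point of codimension $d$, where $2\le d\le4$. By induction on $d$, we may assume that the vanishing holds on the punctured spectrum $U$.

We have $H^i(Y,\O_Y)=0$ for $i\ge d$ because of the dimension of the fibers, and for $i=d-1$ by Theorem \ref{thm.top}(a). For $0<i<d-1$, the Cohen--Macaulay hypothesis gives
\[
H^i(Y\setminus Z,\O_Y)=H^i(U,\O_U)=H^{i+1}_\frm(R)=0.
\]
So in this range $H^i(Y,\O_Y)$ is a quotient of $H^i_Z(Y,\O_Y)$, and $H^{i+1}_Z(Y,\O_Y)$ injects into $H^{i+1}(Y,\O_Y)$.

Corollary \ref{cor.H1} takes care of $i=1$. The only remaining case is $d=4$ and $i=2$. Here $H^3_Z(Y,\O_Y)\subseteq H^3(Y,\O_Y)=0$. Hence $H^2_Z(Y,\O_Y)=0$ by Corollary \ref{cor.GR}.
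\end{proof}

For DB singularities we use Lemma \ref{lem.serremap} in a different way, to bound the kernel of Frobenius independently of the length of the Witt vectors.

\begin{theorem}\label{thm.DB}
Let $x\in X$ be a normal isolated singularity of a fourfold, and let $\pi\colon Y\to X$ be a good resolution with exceptional divisor $E$. If $X$ is $F$-injective and of lc type, then $R^i\pi_*\O_Y(-E)=0$ for all $i>0$.
\end{theorem}

\begin{proof}
Localize at $x$, and put $\sI=\O_Y(-E)$ and $U=Y\setminus E$. For an ideal $\sJ\subseteq\O_Y$, let $W_n\sJ$ be the sheaf of Witt vectors with all components in $\sJ$. Lengths are taken over $W(k)$. By Theorem \ref{thm.top}(b), we have $H^i(Y,\sI)=0$ for $i\ge3$. To treat $i=1,2$, we need two facts about Frobenius.

First, there is an $e$, independent of $n$, such that
\begin{equation}\label{eq.nil}
F^e=0\ \text{ on }H^i(Y,W_n\sI)\qquad\text{for all }i>0.
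\end{equation}
Indeed, by \cite[5.7.12]{RG71} there is an $\frm$-primary ideal $\mathfrak a$ whose blow-up $Y'$ admits a morphism $g\colon Y'\to Y$ over $X$. For $l\gg0$, the sheaf $\sJ=g_*(\mathfrak a^l\O_{Y'})$ is an ideal with radical $\sI$. By Serre vanishing for $Y'\to Y$ and $Y'\to X$, it has no higher cohomology, and hence neither does $W_n\sJ$. If $\sI^{p^e}\subseteq\sJ$, then $F^e$ on $W_n\sI$ factors through $W_n\sJ$. This proves \eqref{eq.nil}.

Second,
\begin{equation}\label{eq.bij}
F\ \text{ is bijective on }H^i(U,W_n\O_U)=H^{i+1}_\frm(W_nR)\qquad\text{for }i=1,2.
\end{equation}
For $q\le3$ the modules $H^q_\frm(R)$ have finite length, because the singularity is isolated. Frobenius is injective on them, hence bijective. Induction on $n$, using \eqref{eq.V} and the four lemma, shows that it is injective on the finite length modules $H^q_\frm(W_nR)$. This proves \eqref{eq.bij}.

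By \eqref{eq.nil} and \eqref{eq.bij}, the map $H^i(Y,W_n\sI)\to H^i(U,W_n\O_U)$ is zero for $i=1,2$. Therefore
\begin{equation}\label{eq.onto}
H^i_E(Y,W_n\sI)\to H^i(Y,W_n\sI)\ \text{ is surjective for }i=1,2.
\end{equation}
Since $H^1_E(Y,\O_Y)=0$, it follows that $H^1(Y,\sI)$ is a quotient of $H^0(E,\O_E)$. Frobenius is surjective on this reduced finite $k$-algebra, so \eqref{eq.nil} gives $H^1(Y,\sI)=0$.

Let $\rho$ be the length of $H^2(Y,\sI)$. Since $H^1(Y,\sI)=H^3(Y,\sI)=0$, the module $H^2(Y,W_n\sI)$ has length $n\rho$. For $i=2$, the kernel of \eqref{eq.onto} is a quotient of $H^1(U,W_n\O_U)$, so $F$ is surjective on it. Thus every element of $H^2(Y,W_n\sI)$ lifts to an element killed by $F^e$. Consequently,
\begin{equation}\label{eq.lower}
\operatorname{length}\ker\bigl(F\colon H^2_E(Y,W_n\sI)\to H^2_E(Y,W_n\sI)\bigr)\ge n\rho/e.
\end{equation}

The kernel in \eqref{eq.lower} is a quotient of $H^1_E(Y,W_n\sI/F)$, where $/F$ denotes the cokernel of Frobenius. Since $E$ is reduced, the sequence
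\[
0\to W_n\sI/F\to W_n\O_Y/F\to W_n\O_E/F\to0
\]
is exact. We apply Lemma \ref{lem.serremap} with $D=\Sigma=0$, both on $Y$ and on the components $E_i$ of $E$.

On $Y$, the lemma embeds $H^1_E(Y,W_n\O_Y/F)$ in $H^1_E(Y,\Omega^1_Y)$, which has finite length by \eqref{eq.duality}. On $E$, it embeds $W_n\O_E/F$ in $\bigoplus_i\Omega^1_{E_i}$. Here we use that $p$-th roots on the components of an snc divisor agree on the intersections, and hence glue. Both embeddings are linear up to a twist by a power of Frobenius, which does not affect lengths. Therefore
\[
n\rho/e\le\operatorname{length}H^1_E(Y,\Omega^1_Y)+\sum_i\dim_kH^0(E_i,\Omega^1_{E_i})
\]
for every $n$. It follows that $\rho=0$.
\end{proof}

\begin{remark}\label{rem.five}
Both proofs use the vanishing in degree three to lift classes of degree two to Witt vectors of arbitrary length. In dimension four this vanishing comes from Theorem \ref{thm.top}. In dimension five that theorem concerns degree four instead. Our arguments then leave open the possibility that the second and third direct images are both nonzero, or that only the third is.
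\end{remark}

\section{Applications to deformations and direct summands}

The deformation theorem of \cite{KS} becomes false in characteristic $p$ if one replaces DB by $F$-injective \cite{SS26}. For $\bQ$-Gorenstein total spaces, however, strong $F$-regularity and $F$-purity do deform. In dimension four, the Main Theorem converts this into the conclusions of the theorems of Elkik and of Kov\'acs and Schwede.

\begin{corollary}
Let $X$ be a normal $\bQ$-Gorenstein fourfold admitting a log resolution, and let $H\subseteq X$ be an effective Cartier divisor.
\begin{enumerate}
\item[(a)] If $H$ is strongly $F$-regular, then $X$ has rational singularities near $H$.
\item[(b)] If $H$ is $F$-pure, then every isolated singularity of $X$ that lies on $H$ and admits a good resolution is DB.
\end{enumerate}
\end{corollary}

\begin{proof}
Near $H$, the variety $X$ is strongly $F$-regular in case (a) by \cite{AKM98}, and $F$-pure in case (b) by \cite{PS23}. Apply Theorems \ref{thm.rational} and \ref{thm.DB}.
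\end{proof}

We also obtain a version of Boutot's theorem \cite{Bou87} in characteristic $p$.

\begin{corollary}
Let $X=\Spec R$ be an affine fourfold admitting a log resolution. Suppose that $R$ is a subring of a regular domain of finite type over $k$, and a direct summand of it as an $R$-module. Then $X$ has rational singularities.
\end{corollary}

\begin{proof}
Such a ring is strongly $F$-regular \cite[Theorem 3.1]{HH89}.
\end{proof}

Finally, a resolution of a globally $F$-regular variety need not be Frobenius split. In dimension four it nevertheless inherits the basic vanishing theorems.

\begin{corollary}
Let $X$ be a projective globally $F$-regular fourfold, $\pi\colon Y\to X$ a log resolution, and $\sL$ a nef line bundle on $X$. Then $H^i(Y,\pi^*\sL)=0$ for $i>0$. If $\sL$ is also big, then $H^i(Y,\omega_Y\otimes\pi^*\sL)=0$ for $i>0$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm.rational}, these groups are $H^i(X,\sL)$ and $H^i(X,\omega_X\otimes\sL)$. They vanish by \cite[Section 4]{Smi00} and Serre duality.
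\end{proof}

\end{document}
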